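# An optimal crossing lemma for Jordan curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $n$ Jordan curves or arcs in general position with $T\ge n$ touching pairs determine $\Omega(T\log(T/n))$ intersection points. This proves a conjecture of Pach, Rubin and Tardos and is best possible. The best previous bounds were $\Omega(T(\log\log(T/n))^{1/504})$ in general and $\Omega(T\sqrt{\log(T/n)/\log\log(T/n)})$ for graphs of continuous functions on $\mathbb R$. As a consequence, the Richter–Thomassen conjecture holds with error term $O(n^2/\log n)$.

## 1. Introduction

A *curve* is a Jordan arc or a closed Jordan curve in the plane. A family of curves is in *general position* if any two have finitely many common points and no three have a common point. Two curves *touch* if they have exactly one common point and do not properly cross there. That point is a *touching*.

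Throughout, $n$ is the number of curves, $T$ the number of touchings, $X$ the number of all intersection points, and $t=T/n$. Logarithms are binary.

### Previous results

Richter and Thomassen [11] conjectured that $X\ge(1-o(1))n^2$ for pairwise intersecting closed curves. Pach, Rubin and Tardos [8] proved this for curves made of a bounded number of $x$-monotone pieces. Their main tool was the bound
$$X=\Omega\big(T\sqrt{\log t/\log\log t}\big)$$
for graphs of continuous functions on $\mathbb R$.

They later proved the full Richter–Thomassen conjecture [9, 10], and obtained the best bounds known until now:

- $X=\Omega(T(\log\log t)^{1/504})$ for arbitrary curves.
- $X=\Omega(T(\log\log n)^{1/12})$ for pairwise intersecting curves. (The exponent $1/8$ stated in [9] was corrected in [10].) For closed curves this gives $X\ge n^2-O(n^2/(\log\log n)^{1/12})$.

They conjectured that $X=\Omega(T\log t)$ always holds [10, Conjecture 1], and that $X=\Omega(T\log n)$ for pairwise intersecting curves [9, Conjecture 3].

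A logarithmic separation was known for two families of graphs of functions, one lying entirely below the other. This is due to Fox, Frati, Pach and Pinchasi [3]. Stronger bounds hold when the number of intersections per pair is bounded; see [1, 2]. We make neither assumption.

### New results

**Theorem 1.** *There is an absolute constant $c_0>0$ such that every family of $n$ curves in general position with $T\ge n$ touchings satisfies*
$$X\ge c_0\,T\log(T/n).$$

The bound is optimal throughout its range. Fox et al. [3] constructed $2r$ curves with at least $r^2$ touchings and $O(r^2\log r)$ intersection points. For $2\le r\le n/2$, disjoint copies of their example give $T=\Theta(nr)$ and $X=O(nr\log r)$.

**Corollary 2.** *For curves in general position:*

1. *If $t$ exceeds an absolute constant, there are $\Omega(T\log t)$ proper crossings.*
2. *If the curves pairwise intersect, then $X=\Omega(T\log n)$.*
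3. *If the curves are closed and pairwise intersect, then $X\ge n^2-O(n^2/\log n)$.*
4. *If each of $n$ red curves touches each of $n$ blue curves, there are $\Omega(n^2\log n)$ proper crossings between curves of the same colour.*

*Proof.* For (1), remove by local perturbations all intersection points that are neither touchings nor proper crossings. Apply Theorem 1 and subtract $T$.

For (2), use Theorem 1 if $T\ge n^{3/2}$, and $X\ge\binom n2$ otherwise.

For (3), two intersecting closed curves that do not touch meet at least twice, so $X\ge n(n-1)-T$. If $X\le n^2$, then $T=O(n^2/\log n)$ by (2).

Part (4) follows from (1). ∎

Unbounded curves can be truncated, so (1) improves Corollary 4 of [8] to the optimal order and removes its monotonicity hypothesis. Parts (3) and (4) strengthen Theorems 1 and 7 of [8]. Outside the complete bipartite case (4), we do not address the two-coloured variant [8, Theorem 3], which counts only crossings within colour classes.

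### Method

We redraw the curves using a circle packing. We then follow each touching through about $\log t$ nested squares, each $M$ times smaller than the last, where $M$ is a large constant. If $X$ is much smaller than $T\log t$, then at most scales the two curves are almost straight and the touching lies in few lenses.

An almost straight arc meets $O(M)$ of the $M^2$ subsquares of a square. We show that, once a certain label is known, such a touching is confined to only $O(\sqrt M)$ subsquares along one of its curves. The labels are monotone across scales, so there are few label sequences. This leaves too few possible descriptions for the touchings.

Besides elementary plane topology, we use three classical theorems.

- **Koebe [5].** Every finite simple planar graph is the tangency graph of a family of discs with disjoint interiors.
- **Whitney [13].** The embedding of a 3-connected planar graph in the sphere is unique up to homeomorphism.
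- **Hardy–Littlewood** (see [12, Chapter I]). If $\mathcal M\rho(x)$ is the supremum of the averages of $|\rho|$ over discs centred at $x\in\mathbb R^2$, then $\|\mathcal M\rho\|_2\le C\|\rho\|_2$.

Several ideas have precedents. Circle packings were used to give geometry to planar graphs in, for example, the separator theorem of [6]. That a curve of finite length is almost straight at most scales is the theme of Jones [4]; Lemma 4 is an elementary variant, combined with the usual proof of Carleson's embedding theorem. Charging lenses across scales comes from [8, 10]. The wedge argument was motivated by the $O(n\log n)$ bound of Pach and Sharir [7] on touchings among graphs of functions that pairwise meet at most once.

**Constants.** Let $M=m^2$, where $m$ is a sufficiently large integer constant. The letter $C$ denotes positive absolute constants that do **not** depend on $M$. The letter $K$ denotes positive constants that depend only on $M$. Both may change from line to line.

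## 2. A good drawing

### 2.1 Reductions

As observed in [10], we may assume that all curves are closed. Indeed, make the curves polygonal by a homeomorphism, and replace each arc by the boundary of a thin band along it. Near a touching, place the band on the side away from the other curve; if the touching is an endpoint, taper the band to that point. This preserves all touchings and multiplies the number of intersection points by at most 4. We ignore curves that meet no other curve.

The union of the curves is now a 4-regular plane multigraph. Subdividing every edge twice gives a simple plane graph with
$$N\le 20X$$
vertices. Add edges to make it a triangulation and apply the theorems of Koebe and Whitney. We may then assume that each vertex $z$ is the centre of a disc $\Delta_z$ of radius $r_z$, that these discs have disjoint interiors, and that each edge is a segment joining the centres of tangent discs. The part of the curves in $\Delta_z$ consists of at most four radii.

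Independently and uniformly at random, orient each curve and colour it red or blue. *Select* a touching if its curves have different colours, the blue curve is on the left of the red one, and the red curve is on the right of the blue one. This has probability $1/8$. Fix a choice with at least $T/8$ selected touchings.

All selected touchings on a given curve occur on the same side of it, its *touched side*. At a selected touching, the four half-edges have the cyclic order

> red outgoing, blue outgoing, blue incoming, red incoming.

The *forward sector* of the touching is the sector between the two outgoing half-edges, taken in an arbitrarily small neighbourhood of the point.

### 2.2 Squares and their weights

A *square* means a set $M^i([x,x+1)\times[y,y+1))$ with $i,x,y\in\mathbb Z$. A square $Q$ has side $\ell(Q)$, one parent, and $M^2$ children of side $h(Q)=\ell(Q)/M$.

Let $B(Q)$, $D(Q)$ and $D^*(Q)$ be the open discs concentric with $Q$ of radii $\ell(Q)$, $4\ell(Q)$ and $12\ell(Q)$. Each of these discs for a child is contained in the corresponding disc for its parent. Translate the drawing so that no vertex lies on any circle $\partial D(Q)$.

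Define
$$\rho=\sum_z r_z^{-1}\mathbf 1_{\Delta_z},\qquad
w(Q)=\sup_{R\supseteq Q}\frac1{\ell(R)^2}\int_{D^*(R)}\rho,\qquad
\sigma(Q)=\ell(Q)w(Q),$$
where $R$ ranges over squares. The function $w$ is positive and bounded, and $w(Q)\le\|\rho\|_1/\ell(Q)^2$. For a child $Q'$ of $Q$,
$$w(Q)\le w(Q')\le M^2w(Q). \tag{1}$$

Put $F(x)=\sup_{Q\ni x}w(Q)$. Since $F\le C\mathcal M\rho$ and $\int\rho^2=\pi N$, we have
$$\sum_{i\in\mathbb Z}4^i\operatorname{area}\{F\ge2^i\}\le C\int F^2\le CN. \tag{2}$$

Call a square *principal* if $\lfloor\log w\rfloor$ is larger on it than on its parent.

**Lemma 3.**

(a) *The total length of the curves in $\overline{D(Q)}$ is at most $C\ell(Q)(\sigma(Q)+1)$.*

(b) *For $s>0$, at most $CN/s^2$ squares have $\sigma(Q)\ge s$.*

(c) $\sum_{Q\text{ principal}}\sigma(Q)^2\le CN$.

*Proof.* (a) Write $\ell=\ell(Q)$ and consider the discs $\Delta_z$ meeting $\overline{D(Q)}$. Those with $r_z\le4\ell$ lie in $\overline{D^*(Q)}$, and each carries length at most $4r_z=\frac4\pi\int_{\Delta_z}\rho$. Together they contribute at most $C\ell\sigma(Q)$. Each larger disc contains a disc of radius $4\ell$ inside $\overline{D^*(Q)}$. There are therefore at most nine of them, and each contributes at most $32\ell$.

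(b) The squares of side $\ell$ with $\sigma\ge s$ are disjoint subsets of $\{F\ge s/\ell\}$. Summing over the powers $\ell$ of $M$, their total number is at most
$$\int\sum_{\ell\ge s/F(x)}\ell^{-2}\,dx\le 2s^{-2}\int F^2 .$$

(c) The principal squares with $\lfloor\log w\rfloor=i$ are disjoint subsets of $\{F\ge2^i\}$, and each has $\sigma(Q)^2\le4^{i+1}\operatorname{area}(Q)$. Apply (2). ∎

A curve $c$ is *long for $Q$* if its diameter exceeds $8\ell(Q)$. A *strand of $Q$* is a component of $c\cap D(Q)$ that meets $Q$, where $c$ is long for $Q$. A strand $\gamma$ is an oriented open arc with distinct initial and terminal points $\gamma^-,\gamma^+\in\partial D(Q)$. We write $\gamma[x,y]$ for a subarc of its closure. Each strand has length at least $\ell(Q)$, so Lemma 3(a) gives
$$\#\{\text{strands of }Q\}\le C(\sigma(Q)+1). \tag{3}$$

### 2.3 Straightness

Fix a set $\Theta$ of at most $CM$ unit vectors such that every unit vector is within distance $1/(16M)$ of one of them. Choose it so that, for each $\theta\in\Theta$, the function $\langle\theta,\cdot\rangle$ takes distinct values at distinct vertices.

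A *$Q$-peak* of a curve $c$ is a pair $(z,\theta)\in c\times\Theta$ for which some subarc of $c$ in $\overline{D(Q)}$, called a *witness*, has these properties:

- it contains $z$, and $\langle\theta,\cdot\rangle$ attains its maximum on the subarc at $z$;
- at both its endpoints, $\langle\theta,\cdot\rangle$ is at most $\langle\theta,z\rangle-h(Q)/2$.

Such a point $z$ is necessarily a vertex. Let $p(c,Q)$ be the number of $Q$-peaks of $c$, and let $p(Q)=\sum_c p(c,Q)$.

**Lemma 4.**

(a) *If $p(c,Q)=0$, every subarc of $c$ in $\overline{D(Q)}$ lies within distance $h(Q)$ of the segment joining its endpoints.*

(b) *If $Q'$ is a child of $Q$, a strand of $Q$ on $c$ contains at most $1+p(c,Q)$ strands of $Q'$.*

(c) $\sum_{Q:\,\sigma(Q)\ge1}p(Q)\sigma(Q)\le KN$.

*Proof.* Write $h=h(Q)$. Suppose a subarc in $\overline{D(Q)}$ has a point at distance at least $h$ from the segment joining its endpoints. In some unit direction, that point is higher than both endpoints by at least $h$. Replacing the direction by a nearest $\theta\in\Theta$ changes these differences by at most $8\ell(Q)/(16M)=h/2$. So the highest point of the subarc in direction $\theta$ gives a $Q$-peak in its interior. This proves (a).

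For (b), choose a point of $Q'$ on each of the strands of $Q'$ in question, and order these points along the given strand. Between consecutive points the strand leaves $D(Q')$, so it reaches distance more than $h$ from $Q'$. By the preceding paragraph, there is a $Q$-peak strictly between each two consecutive points.

For (c), we first show that every square $R$ satisfies
$$\sum_{Q\subseteq R}p(Q)\ell(Q)\le K\ell(R)(\sigma(R)+1). \tag{4}$$
Fix $c$ and $\theta$. For each $z$ such that $(z,\theta)$ is a $Q$-peak of $c$ for some $Q\subseteq R$, let $h_z$ be the largest corresponding $h(Q)$, and fix a witness for that square. At each scale, $z$ lies in at most $C$ discs $\overline{D(Q)}$. Thus this peak contributes at most $CMh_z$ to the left side of (4).

Suppose that $\langle\theta,z\rangle-h_z/2<y<\langle\theta,z\rangle$. The component of $c\cap\{\langle\theta,\cdot\rangle>y\}$ containing $z$ lies in the witness, and $z$ is its unique highest point. For fixed $y$, different points $z$ therefore give different components. The initial points of these components are distinct points of $c\cap\overline{D(R)}$ at height $y$. Integrating over $y$ gives
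$$\sum_z h_z/2\le\operatorname{length}\big(c\cap\overline{D(R)}\big).$$
Summing over $c$ and $\theta$ and using Lemma 3(a) proves (4).

Now let $\mathcal F_i$ consist of the squares with $\sigma\ge1$ and $\lfloor\log w\rfloor=i$. Their sides are bounded above. The maximal members $R$ of $\mathcal F_i$ are disjoint subsets of $\{F\ge2^i\}$. By (4),
$$\sum_{Q\in\mathcal F_i}p(Q)\sigma(Q)\le 2^{i+1}\sum_R K\ell(R)\sigma(R)\le K4^i\operatorname{area}\{F\ge2^i\}.$$
Sum over $i$ and apply (2). ∎

## 3. The wedge lemma

In this section fix a square $Q$. Rescale so that $\ell(Q)=1$, and write $h=1/M$, $B=B(Q)$ and $D=D(Q)$. Strands called $\alpha,\beta,\alpha',\beta'$ belong to curves called $a,b,a',b'$, respectively.

Let $e\in Q$ be a selected touching of $a$ and $b$. Its *wedge* $W(e)=W_Q(e)$ is the component of $B\setminus(a\cup b)$ containing its forward sector. Here we remove the whole curves, not just the strands through $e$. This ensures that the wedge can only shrink when $Q$ is replaced by the child containing $e$.

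Call $e$ *straight in $Q$* if both its curves are long for $Q$ and have no $Q$-peak. Let $\alpha,\beta$ be the strands through such a touching. Their four halves cut $D$ into four Jordan domains. Let $V(e)$ be the one containing the forward sector. It is bounded by $\alpha[e,\alpha^+]$, $\beta[e,\beta^+]$ and an arc of $\partial D$, which we call its *mouth*. It lies on the touched side of each of these two half-strands. Since $W(e)$ is connected and avoids $\partial V(e)$, we have $W(e)\subseteq V(e)$.

**Lemma 5.** *If $e$ is straight, then the mouth of $V(e)$ has length at most $Ch$, and $|\alpha^--\beta^-|\le Ch$. Moreover, $V(e)\cap B$ is disjoint from $a\cup b$.*

*Proof.* The point $e$ is at distance at least 3 from $\partial D$. By Lemma 4(a), it is within $h$ of the segment $\alpha^-\alpha^+$. Hence both angles between the rays from $e$ to $\alpha^-$ and $\alpha^+$ are at least $\pi-Ch$. The same holds for $\beta$.

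The four half-strands meet only at $e$, so their ends occur on $\partial D$ in the cyclic order $\alpha^+,\beta^+,\beta^-,\alpha^-$. The arcs between $\alpha^+,\beta^+$ and between $\beta^-,\alpha^-$ therefore subtend angles at most $Ch$ at $e$. This proves the first two assertions.

Suppose that $z\in V(e)\cap B$ lies on $a$; the case of $b$ is the same. The component of $a\cap D$ through $z$ is not $\alpha$, and it avoids $\beta$ because $a\cap b=\{e\}$. It therefore stays in $V(e)$, and both its endpoints lie in the mouth. The point $z$ is then at distance at least $3-Ch>h$ from the segment joining these endpoints. This contradicts Lemma 4(a). ∎

The angle estimate also shows that $\alpha^-$ and $\beta^-$ are at distance at least 5 from the mouth.

Let $\gamma$ be a strand on a curve $c$, and let $e\in\gamma$ be a touching. A curve $d\ne c$ *brackets $e$ on $\gamma$* if it meets $\gamma$ both before and after $e$.

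**Lemma 6 (wedge lemma).** *Let $e,f,g$ be straight touchings in $Q$, on the pairs of strands $(\alpha,\beta)$, $(\alpha',\beta)$ and $(\alpha,\beta')$, respectively. Suppose that $f$ comes after $e$ on $\beta$, that $g$ comes after $e$ on $\alpha$, and that*
$$|g-e|>|f-e|+4h.$$
*Then at least one of the following holds:*

1. *$a$ brackets $f$ on $\alpha'$;*
2. *$a'$ brackets $g$ on $\beta'$;*
3. *$W(f)$ and $W(g)$ are disjoint subsets of $W(e)$.*

*Proof.* Assume that the first two alternatives fail.

*Step 1: $\alpha'$ divides $V(e)$.* Near $f$, both halves of $\alpha'$ lie on the touched side of $\beta$, and hence in $V(e)$. By Lemma 5 applied to $f$, the initial point of $\alpha'$ is within $Ch$ of $\beta^-$, so it lies outside $\overline{V(e)}$. Follow $\alpha'$ backwards from $f$ until it first meets $\partial V(e)$ again, at a point $y\in D$. Since $a'\cap b=\{f\}$, the point $y$ lies on $\alpha$, after $e$.

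Because alternative 1 fails, $\alpha'$ does not meet $a$ after $f$. It therefore stays in $V(e)$ after $f$ and ends in the mouth. The two crosscuts $\alpha'[y,f]$ and $\alpha'[f,\alpha'^+]$ divide $V(e)$ into three Jordan domains:

- a triangle with corners $e,f,y$;
- the domain $V(f)$;
- a domain $U$ bounded by $\alpha[y,\alpha^+]$, $\alpha'[y,\alpha'^+]$ and part of the mouth.

*Step 2: $g$ comes after $y$ on $\alpha$.* Let $\xi$ be the coordinate in the direction from $e$ to $\alpha^+$, with $\xi(e)=0$. The initial point of $\alpha'$ is within $Ch$ of $\alpha^-$, so its $\xi$-coordinate is negative. Lemma 4(a), applied to the part of $\alpha'$ up to $f$, gives
$$\xi(y)\le|f-e|+h.$$
If $g\in\alpha[e,y]$, the same lemma gives $\xi(g)\le|f-e|+2h$. Also, $g$ is within $h$ of the segment $e\alpha^+$, so
$$|g-e|\le\xi(g)+2h\le|f-e|+4h.$$
This contradicts the hypothesis.

*Step 3: $V(g)\subseteq U$.* By Step 2, both halves of $\beta'$ lie in $U$ near $g$. The initial point of $\beta'$ is within $Ch$ of $\alpha^-$, so it lies outside $\overline U$. Since $b'\cap a=\{g\}$, the strand $\beta'$ must meet $\alpha'$ before $g$.

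Because alternative 2 fails, $\beta'$ does not meet $\alpha'$ after $g$. Thus $\beta'[g,\beta'^+]$ is a crosscut of $U$ ending in the mouth, and it cuts off $V(g)$. In particular, $V(f)$ and $V(g)$ are disjoint subsets of $V(e)$.

*Step 4: the wedges.* It follows that $W(f)$ and $W(g)$ are disjoint connected subsets of $V(e)\cap B$. By Lemma 5, this set avoids $a\cup b$. The arc $\beta[e,f]$ is within $h$ of $Q$, so it lies in $B$. A path running closely alongside it in $V(e)\cap B$ joins the forward sectors of $e$ and $f$. Hence $W(f)\subseteq W(e)$. The same argument along $\alpha[e,g]$ gives $W(g)\subseteq W(e)$. ∎

## 4. Scales and labels

Let $s=M^{L+1}$, where the positive integer $L$ is chosen below. Call a square *heavy* if $\sigma(Q)\ge s$.

Assign each selected touching to whichever of its two curves has the smaller diameter, breaking ties arbitrarily. For a curve $a$, let $\ell_a$ be the largest power of $M$ with $8\ell_a<\operatorname{diam}a$. Discard a touching assigned to $a$ if the square of side $\ell_a$ containing it is not heavy.

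The curve $a$ meets at most $K$ squares of side $\ell_a$. In any one of them, distinct touchings assigned to $a$ involve distinct other curves, all long for that square. By (3), a square that is not heavy contains at most $Cs$ such touchings. So at most $K_0sn$ touchings are discarded in total, where $K_0$ depends only on $M$.

Let $L$ be the largest integer with $K_0M^{L+1}n\le T/16$. If $L<1$, then $t\le K$ and Theorem 1 follows from $X\ge T$. So assume $L\ge1$. The set $E$ of remaining selected touchings satisfies $|E|\ge T/16$, and $\log t\le KL$. Since $N\le20X$, it suffices to prove
$$L|E|\le KN. \tag{5}$$

Every $e\in E$ lies in a heavy square for which both its curves are long. Since $w$ is bounded, there is a smallest heavy square $H(e)$ containing $e$. Let
$$Q_0(e)\supset Q_1(e)\supset Q_2(e)\supset\cdots$$
be all the squares that contain $e$ and are properly contained in $H(e)$. Both curves through $e$ are long for all of them. By minimality of $H(e)$ and by (1),
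$$1\le\sigma(Q_j(e))<s\qquad(0\le j\le L). \tag{6}$$

For a square $Q$, put
$$E(Q)=\{e\in E: Q=Q_j(e)\text{ for some }j\ge0\}.$$
If $e\in E(Q)$, then $H(e)$ is the smallest heavy square containing $Q$. Thus $H(e)$ and the index $j$ are the same for all $e\in E(Q)$. We call $j$ the *depth* of $Q$. It also follows that $E(Q_{j+1}(e))\subseteq E(Q_j(e))$.

Call $Q$ *active* if $E(Q)\neq\emptyset$ and its depth is less than $L$. Then
$$\sum_{Q\text{ active}}|E(Q)|=L|E|. \tag{7}$$
A pair of curves has at most one touching. So (3) and (6) show that, for every square of depth at most $L$ and every curve $c$,
$$|E(Q)\cap c|\le C\sigma(Q),\qquad |E(Q)|\le C\sigma(Q)^2. \tag{8}$$

For a strand $\gamma$ of $Q$, let $k_Q(\gamma)=|E(Q)\cap\gamma|$. For $e\in E(Q)$, let $A_Q(e)$ be the number of touchings in $E(Q)$ whose forward sectors lie in $W_Q(e)$. This count includes $e$ itself. If $\alpha,\beta$ are the strands through $e$, the *label* of $e$ in $Q$ is $\lambda_Q(e)=(u_Q(e),v_Q(e))$, where
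$$u_Q(e)=\lfloor\log A_Q(e)\rfloor,\qquad
v_Q(e)=\big\lfloor\log\max\{k_Q(\alpha),k_Q(\beta)\}\big\rfloor.$$

**Lemma 7.** *As $e$ ranges over $E$, the sequence $(\lambda_{Q_j(e)}(e))_{0\le j<L}$ takes at most $(C\log M)^{2L}$ values.*

*Proof.* As $j$ increases, the set $E(Q_j(e))$, the wedge of $e$ and the two strands through $e$ all shrink. Both coordinates of the label are therefore nonincreasing. By (6) and (8), they lie in $\{0,\dots,r\}$ for some $r\le CL\log M$. There are $\binom{r+L}{L}\le(C\log M)^L$ nonincreasing sequences of length $L$ in this set. ∎

## 5. Many lenses or few possible locations

Let $\delta\in(0,1/2)$ be a small constant depending only on $M$; it is fixed in the proof of Lemma 9. Let $Q$ be active and $e\in E(Q)$.

- Call $e$ *crowded in $Q$* if, for one of its two strands $\gamma$, the child containing $e$ contains more than half of $E(Q)\cap\gamma$.
- Call $e$ *rich in $Q$* if it is not crowded and, for one of its two strands $\gamma$, at least $\delta^2k_Q(\gamma)$ curves bracket $e$ on $\gamma$.

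**Lemma 8.** *There are at most $KN$ pairs $(Q,e)$ with $Q$ active and $e$ rich in $Q$.*

*Proof.* For an ordered pair $(c,d)$ of distinct curves meeting at least twice, call each component of $c\setminus d$ a *lens*. There are at most $2N$ lenses. If $d$ brackets $e$ on a strand $\gamma\subset c$, then some lens of $(c,d)$ contains $e$ and is contained in $\gamma$.

Let each lens $\Lambda$ pay $1/k_Q(\gamma)$ to the pair $(Q,e)$ whenever $Q$ is active, $\gamma$ is a strand of $Q$ containing $\Lambda$, and $e\in E(Q)\cap\Lambda$ is not crowded in $Q$. Every rich pair receives at least $\delta^2$. It suffices to show that each lens pays at most $C$ in total.

Fix $\Lambda$, and let $\ell^*$ be the smallest power of $M$ with $\ell^*\ge\operatorname{diam}\Lambda$.

First consider squares with $\ell(Q)<\ell^*$. A payment requires $\Lambda\subset D(Q)$, so $8\ell(Q)>\ell^*/M$. As $M\ge8$, this forces $\ell(Q)=\ell^*/M$. At most $C$ squares of this size have $\Lambda\subset D(Q)$, and $\Lambda$ pays at most 1 in each.

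Now consider a touching $e$ that is paid by $\Lambda$ in some square of side at least $\ell^*$. Let $Q^*$ be the square of side $\ell^*$ containing $e$. Then $e\in E(Q^*)$, although $Q^*$ need not be active. Also $\Lambda\subset D(Q^*)$, so $\Lambda$ lies in a single strand $\gamma^*$ of $Q^*$.

Pass from $Q^*$ to successively larger squares $Q_j(e)$, following the strand that contains $\Lambda$. Its value $k_Q(\gamma)$ never decreases. It at least doubles on entering a square in which $e$ is not crowded. Hence $\Lambda$ pays $e$ at most $2/k_{Q^*}(\gamma^*)$ over all squares of side at least $\ell^*$. Summing over the touchings with a given $Q^*$ gives at most 2. Finally, $\Lambda$ meets at most $C$ squares of side $\ell^*$. ∎

**Lemma 9.** *For each active square $Q$ there are*

- *a set $Z(Q)\subseteq E(Q)$ with $|Z(Q)|\le|E(Q)|/400$, and*
- *for each strand $\gamma$ of $Q$ and each label $\lambda$, a list $\mathcal L(Q,\gamma,\lambda)$ of at most $C\sqrt M$ children of $Q$,*

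*with the following property. If $e\in E(Q)\setminus Z(Q)$ is straight and not rich in $Q$, then for one of its two strands $\gamma$, the child containing $e$ belongs to $\mathcal L(Q,\gamma,\lambda_Q(e))$.*

*Proof.* We drop the subscript $Q$ and write $h=h(Q)$. Divide $Q$ into $m^2$ *blocks* of side $mh$, each consisting of $m\times m$ children. By Lemma 4(a), a strand of a curve with no $Q$-peak lies within $h$ of a segment. Consequently it meets at most $CM$ children and at most $Cm$ blocks. Its part in any disc of radius $6mh$ meets at most $Cm$ children.

If a child contains more than half of $E(Q)\cap\gamma$, put it in every list for $\gamma$. This covers the crowded touchings.

Call a touching of $E(Q)$ *plain* if it is straight, not crowded and not rich. Of its two strands, call the one with larger $k$ *major* and the other *minor*, breaking ties arbitrarily. Let $P(\beta)$ be the set of plain touchings with major strand $\beta$. The minor strands of distinct members of $P(\beta)$ belong to distinct curves.

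*Step 1: the exceptional set.* Put $e\in P(\beta)$ in $Z(Q)$ if either of the following holds.

- **(Z1)** Fewer than $2\delta k(\beta)$ touchings $f\in P(\beta)$ lie in the same child as $e$ and have $u(f)\ge u(e)$.
- **(Z2)** For at least $\delta k(\beta)$ touchings $f\in P(\beta)$, the curve containing the minor strand of $e$ brackets $f$ on the minor strand of $f$.

In each child, at most $2\delta k(\beta)$ members of $P(\beta)$ satisfy (Z1): consider one of them with least $u$. So at most $CM\delta k(\beta)$ members satisfy (Z1) altogether.

A touching $f\in P(\beta)$ is neither crowded nor rich. It is therefore bracketed on its minor strand $\alpha'$ by fewer than $\delta^2k(\alpha')\le\delta^2k(\beta)$ curves. There are thus at most $\delta^2k(\beta)^2$ pairs $(e,f)$ of the kind counted in (Z2). So at most $\delta k(\beta)$ members of $P(\beta)$ satisfy (Z2).

Since $\sum_\beta k(\beta)=2|E(Q)|$, we get $|Z(Q)|\le CM\delta|E(Q)|$. Fix $\delta$ so that this is at most $|E(Q)|/400$.

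Call $e\in P(\beta)\setminus Z(Q)$ *supported* if some $e^*\in P(\beta)\setminus Z(Q)$ has the same label, lies in the same block, comes after $e$ on $\beta$, and satisfies $|e^*-e|>3h$. Otherwise call $e$ *unsupported*.

*Step 2: unsupported touchings.* Fix a major strand $\beta$ and a label $\lambda$. Within one block, any two unsupported touchings with these data are at distance at most $3h$. They therefore occupy at most $C$ children per block, and at most $Cm$ children in all. Add these children to $\mathcal L(Q,\beta,\lambda)$.

*Step 3: supported touchings.* Fix a minor strand $\alpha$ and a label $\lambda$. We claim that any two supported touchings with these data are at distance at most $6mh$. They then occupy at most $Cm$ children, and adding these to $\mathcal L(Q,\alpha,\lambda)$ completes the proof.

Suppose instead that $e,g$ are two such touchings, with $g$ after $e$ on $\alpha$ and $|g-e|>6mh$. Let $\beta,\beta'$ be their respective major strands. Since their labels agree,
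$$u(g)=u(e),\qquad k(\beta')<2k(\beta).$$

Let $e^*$ be as in the definition of support for $e$. As $e^*$ fails (Z1), its child contains at least $2\delta k(\beta)$ touchings $f\in P(\beta)$ with $u(f)\ge u(e)$. As $e$ fails (Z2), for at least $\delta k(\beta)$ of these the curve $a\supset\alpha$ does not bracket $f$ on the minor strand of $f$. Take any such $f$, with minor strand $\alpha'\subset a'$.

The point $f$ comes after $e$ on $\beta$. Otherwise $e\in\beta[f,e^*]$, and Lemma 4(a) would give $|e-e^*|\le(1+\sqrt2)h<3h$. Also, $f$ and $e$ lie in the same block, so
$$|f-e|+4h\le\sqrt2\,mh+4h<|g-e|.$$
Hence Lemma 6 applies. Its first alternative fails by the choice of $f$. Its third alternative would imply $A(f)+A(g)\le A(e)$, whereas
$$A(f)+A(g)\ge2^{u(e)+1}>A(e).$$
So $a'$ brackets $g$ on $\beta'$.

Different choices of $f$ give different curves $a'$. Thus at least $\delta k(\beta)>\delta k(\beta')/2\ge\delta^2k(\beta')$ curves bracket $g$ on $\beta'$. This is impossible, because $g$ is neither crowded nor rich. ∎

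## 6. Proof of Theorem 1

We prove (5). Let $e\in E$ be a touching of $a$ and $b$, and abbreviate $Q_j=Q_j(e)$. Define
$$\operatorname{cost}(e)=\sum_{j=0}^{L-1}\Big(p(a,Q_j)+p(b,Q_j)+\mathbf 1[Q_{j+1}\text{ principal}]+\mathbf 1[e\text{ rich in }Q_j]+\mathbf 1[e\in Z(Q_j)]\Big).$$

We sum this over $e\in E$.

- By (6), (8) and Lemma 4(c), the peak terms total at most $KN$.
- By (8) and Lemma 3(c), the principal terms total at most $CN$.
- By Lemma 8, the rich terms total at most $KN$.
- By Lemma 9 and (7), the last terms total at most $L|E|/400$.

So, for a constant $K_1$ depending only on $M$,
$$\sum_{e\in E}\operatorname{cost}(e)\le K_1N+L|E|/400.$$
If $K_1N\ge L|E|/400$, then (5) holds. Otherwise the average cost is at most $L/200$, so at least half the touchings in $E$ have cost at most $L/100$. Call these touchings *cheap*. We bound their number by encoding them.

Let $e$ be cheap, and write $\lambda_j=\lambda_{Q_j}(e)$. For at least $0.99L$ indices $j<L$, the touching $e$ is straight, not rich, and outside $Z(Q_j)$. By Lemma 9, we can choose a curve $c$ through $e$ and a set $J\subseteq\{0,\dots,L-1\}$ with $|J|\ge0.49L$ such that
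$$p(c,Q_j)=0\quad\text{and}\quad Q_{j+1}\in\mathcal L(Q_j,\gamma_j,\lambda_j)\qquad(j\in J).$$
Here $\gamma_j$ is the strand of $Q_j$ on $c$ through $e$. Put $I=\{j<L:p(c,Q_j)>0\}$. Then $I\cap J=\emptyset$ and $|I|\le0.01L$.

Number the strands of $Q_{j+1}$ contained in $\gamma_j$ as $0,1,2,\dots$ in their order along $\gamma_j$. Let $i_j$ be the number of $\gamma_{j+1}$. By Lemma 4(b), $i_j\le p(c,Q_j)$, and so $\sum_j i_j\le L$.

The touching $e$ is determined by the following successive choices.

1. **The pair $(Q_0,\gamma_0)$.** The square $Q_0$ is a child of a heavy square, and $\sigma(Q_0)<s$. By Lemma 3(b) and (3), there are at most $KN/s$ choices.

2. **The labels $\lambda_0,\dots,\lambda_{L-1}$.** By Lemma 7, there are at most $(C\log M)^{2L}$ choices.

3. **The sets $I,J$ and the numbers $i_0,\dots,i_{L-1}$.** There are at most $3^L\binom{2L}{L}\le12^L$ choices.

4. **The squares $Q_1,\dots,Q_L$, in order.** Suppose $Q_j$ and $\gamma_j$ are known. If $j\in J$, the list leaves at most $C\sqrt M$ choices for $Q_{j+1}$. If $j\in I$, there are at most $M^2$. Otherwise there are at most $CM$, since $\gamma_j$ lies within $h(Q_j)$ of a segment. Then $Q_{j+1}$ and $i_j$ determine $\gamma_{j+1}$. The total number of choices is at most
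$$C^LM^{L+|I|-|J|/2}\le C^LM^{0.765L}.$$

5. **The point $e\in E(Q_L)\cap\gamma_L$.** From $Q_j$ to $Q_{j+1}$, the weight $w$ grows by a factor of at most 2 unless $Q_{j+1}$ is principal. In that case it grows by a factor of at most $M^2$, by (1). At most $0.01L$ of these squares are principal, so
$$\sigma(Q_L)\le \sigma(Q_0)\,M^{-L}\,2^LM^{0.02L}\le s\,2^LM^{-0.98L}.$$
By (8), there are at most $Cs\,2^LM^{-0.98L}$ choices.

Multiplying these bounds gives
$$\frac{|E|}{2}\le KN\left(\frac{C(\log M)^2}{M^{0.215}}\right)^{L}.$$
The constant $C$ does not depend on $M$. We may therefore fix $M$ large enough that the expression in parentheses is at most $1/2$. Then
$$L|E|\le2^L|E|\le KN.$$
This proves (5), and with it Theorem 1. ∎
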